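\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qf}[1]{\langle #1 \rangle}
\newcommand{\Case}[1]{\medskip\noindent{\bf Case #1.}}
\newcommand{\Head}[1]{\medskip\noindent{\bf #1.}}

\newtheorem{Rmk}{Remark}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\numberwithin{equation}{section}

\title[The sharp local-global bound]{The Sharp Local-Global Bound for Quadratic and Hermitian
Lattices of Large Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hermitian lattice, quadratic lattice, Tartakowsky's theorem}
\subjclass[2020]{Primary 11E12, 11E39; Secondary 11D85, 11P55}

\begin{document}

\begin{abstract}
Let $L$ be a positive definite lattice of large rank $k$ whose space is spanned by vectors of norm
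at most $H$. We determine how large an integer can be if $L$ represents it locally but not
globally. For Hermitian lattices over any fixed imaginary quadratic field the answer is
$H^{3+o(1)}$. For quadratic lattices it is $H^{3+2/(k-2)+o(1)}$. We also show that the optimal
exponent of $H$ in the Hsia--Kitaoka--Kneser theorem, for represented lattices of any fixed rank,
tends to $3$ as $k$ grows.
\end{abstract}

\maketitle

\section{Introduction}

Since Lagrange's four square theorem of 1770, a basic problem of number theory has been to decide
which integers a positive definite form represents. In 1929, Tartakowsky \cite{Ta} proved that a
quadratic form in at least five variables represents all but finitely many of the positive integers
that it represents over every $\Z_p$. We call the remaining ones its \emph{exceptions}.

Control of the exceptions lies behind the finite criteria for universality. These include the
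\emph{fifteen theorem} of Conway and Schneeberger (see \cite{Bh}), the \emph{290-theorem} of
Bhargava and Hanke \cite{BH}, and the fifteen theorem of B.~M.~Kim, J.~Y.~Kim and P.-S.~Park
\cite{KKP} for Hermitian lattices over imaginary quadratic fields. All three are proved by
escalation. This method produces lattices generated by vectors of known norms, say at most $H$, and
one must then find the integers that they miss. For a general set of target integers one is led to
the following question: \emph{how large can an exception be in terms of $H$?}

In 1960, Watson \cite{Wa} bounded the exceptions in terms of the determinant $D$. In rank
$k\ge10$ his bound is $O(D)$. This is best possible as a function of $D$, but $D$ is typically of
size $H^k$. In 1999, Hsia and Icaza \cite{HI} obtained explicit bounds in $D$ by arithmetic
methods. In 2008, Browning and Dietmann \cite{BD} used the circle method to give bounds involving
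the size of the coefficients. Their work is the closest to ours; in terms of $H$ alone it gives an
exponent near $4$ when $k$ is large. Rouse \cite{Ro} studied the quaternary case by modular forms.
Recently, Kala, Man, Visser and Yatsyna \cite{KMVY} gave explicit bounds over all totally real
fields and applied them to criterion sets.

In 1978, Hsia, Kitaoka and Kneser \cite{HKK} extended Tartakowsky's theorem to representations of
lattices of rank $m$ and large minimum by a lattice of rank at least $2m+3$. For primitive
representations, the rank condition was weakened by Ellenberg and Venkatesh \cite{EV}. Einsiedler,
Lindenstrauss, Mohammadi and Wieser \cite{ELMW} obtained a version in which the minimum has to
exceed a power of $D$.

In this paper, first, we answer the above question for all ranks $k$ beyond an absolute constant.
The largest exception is $H^{\theta+o(1)}$ in the worst case, where
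\begin{equation}\label{theta}
 \theta=\begin{cases}
   3 & \text{for Hermitian lattices},\\[2pt]
   3+\dfrac{2}{k-2} & \text{for quadratic lattices}.
 \end{cases}
\end{equation}
Second, we show that a quadratic lattice whose rank is large in terms of $m$ and $\eps$ represents
every locally represented lattice of rank $m$ with minimum $\gg H^{3+\eps}$. The number $3$ cannot
be lowered. The precise statements are Theorems \ref{T1} and \ref{T2} at the end of Section 3.

The circle method suffices unless the form has small rank modulo a large integer. In that case we
solve a congruence first and represent the remainder in an orthogonal complement, as in \cite{HKK}
and \cite{HI}. The main new point is a sharp bound for the least solution of this congruence. We
construct a measure on the solutions with small Fourier coefficients. At the frequencies where no
such decay is available, a divisibility property forces the corresponding dual vector to be long.

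\section{Preliminaries}

A \emph{quadratic lattice} is a free $\Z$-module $L$ of finite rank with a positive definite
quadratic form $Q:L\to\Z$. It need not be classical. Let $E$ be an imaginary quadratic field with
ring of integers $\calO$. A \emph{Hermitian lattice} is a finitely generated $\calO$-module, free or
not, on a positive definite Hermitian space $(V,h)$ over $E$, such that $Q(x)=h(x,x)$ is an integer
for all its vectors $x$. We regard it also as a quadratic lattice. We write $k$ for the rank of $L$
over $\Z$ or $\calO$, as the case may be, and $K$ for its rank over $\Z$. Thus $K=k$ or $K=2k$.

We write $n\to L$ if $n\in Q(L)$. We say that $n$ is \emph{locally represented} if $n\in Q(L_p)$
for every prime $p$, where $L_p=L\otimes\Z_p$. The \emph{height} of $L$ is the least $H$ such that
the vectors with $Q(x)\le H$ span $\Q L$ over $\Q$. For a Hermitian lattice, spanning over $E$
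instead would change the height only by a factor depending on $E$.

Implied constants, and the meaning of ``large'', depend only on the ranks, on $\eps$ and on $E$. We
put $\ee(t)=\exp(2\pi it)$.

Let $b(x,y)=Q(x+y)-Q(x)-Q(y)$. Duals $L^\#$, Gram matrices and determinants are taken with respect
to $b$. Let $d_1\mid d_2\mid\dots\mid d_K$ be the elementary divisors of the Gram matrix, let
$D=\prod d_i$, and let $\mu_1\le\dots\le\mu_K$ be the successive minima of $Q$. By the geometry of
numbers \cite{Ca} and Poisson summation,
\[
 \prod\mu_i\asymp D,\qquad \mu_i(L^\#)\,\mu_{K+1-i}(L)\asymp1,
\]
and, for $Y>0$ and any $x_0$,
\begin{equation}\label{gauss}
 \sum_{x\in x_0+L}\exp(-2\pi YQ(x))\ll\prod_i\bigl(1+(Y\mu_i)^{-1/2}\bigr).
\end{equation}
If $Y\mu_1\ge1$, it follows that the sum over $L\setminus\{0\}$ is $O(\exp(-\pi Y\mu_1))$. None of
this requires integrality. If $L$ has height at most $H$, the Cauchy--Schwarz inequality and the
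bound $d_i^{K-i+1}\le D\ll H^K$ give
\begin{equation}\label{basic}
 \mu_1(L^\#)\ge\frac1{4H},\qquad d_i\ll H^{K/(K-i)}\le H^2\quad(i\le K/2).
\end{equation}
Following Watson, we use the sublattices
\[
 L(q)=\{y\in L: b(y,L)\subseteq q\Z\},\qquad [L:L(q)]=\prod_i\frac{q}{\gcd(q,d_i)}.
\]
Note that $qL\subseteq L(q)$ and $Q(L(q))\subseteq\frac q2\Z$. We need four further facts.

\Head{(P1) Interlacing} If $N$ is a sublattice of $L$, then $d_i(L)\mid d_i(N)$. If $N$ is primitive
of corank $c$, then $d_i(N)\mid d_{i+2c}(L)$ \cite{Th}. The same holds over $\Z_p$. By the Smith
normal form, $L$ has a basis $v_1,\dots,v_K$ whose Gram matrix is
\[
 A=\operatorname{diag}(d_1,\dots,d_K)\,U,\qquad U\in GL_K(\Z).
\]
Since $L(d_R)$ contains $v_R,\dots,v_K$, we get $d_i(L(d_R))\mid d_{i+2R}(L)$.

\Head{(P2) Local values} A nondegenerate integer-valued $\Z_p$-lattice of rank at least $4$
represents every element of $4d_4\Z_p$. This is \cite[\S3]{KMVY}, applied to the form $b(x,x)=2Q(x)$;
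see also \cite{HI}.

\Head{(P3) Hermitian elementary divisors} If $L$ is Hermitian, then $d_{2i}/d_{2i-1}$ divides the
discriminant of $E$. Indeed, $L^\#/L$ is an $\calO$-module. At an inert prime, each cyclic factor is
a sum of two equal cyclic groups. At a split prime, the components at the two prime ideals are dual
to each other under $b$, so they are isomorphic groups. At a ramified prime $p$, each cyclic factor
is a sum of two cyclic groups whose orders differ by a factor at most $p$.

\Head{(P4) Short orthogonal sublattices} Let $L$ have height at most $H$. Let $x_1,\dots,x_c\in L$
have norms at most $Z\ge1$, and let $g,J\ge1$ be integers with $c+J<K$. Then $L(g)$ has a primitive
sublattice $N$ of corank at most $c+J$, orthogonal to all the $x_i$, of height
\[
 \ll H\bigl([L:L(g)]^2(HZ)^c\bigr)^{1/J}.
\]
To see this, let $N_0$ be the orthogonal complement of the $x_i$ in $L(g)$. Passing to the kernel of
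a primitive dual vector $w$ multiplies the determinant by $b(w,w)$. Hence
$\det N_0\ll D\,[L:L(g)]^2Z^c$, and
\[
 \prod_{i\le\operatorname{rank}N_0}\frac{\mu_i(N_0)}{\mu_i(L)}\ll[L:L(g)]^2(HZ)^c .
\]
Every factor on the left is at least $1$. So we may take for $N$ the intersection of $N_0$ with the
space spanned by vectors attaining all but its last $J$ successive minima.

\section{Main results}

Let $L$ have height at most $H$, and let $n$ be a large integer that is locally represented by $L$.
Put
\[
 R_0=2000,\qquad R=103R_0,\qquad k_0=10^{13}.
\]
Fix $0<\eps<1/2$. We will show that $n\to L$ in each of the following cases.

\medskip
\begin{center}
\begin{tabular}{l|l|l|l}\hline
 Case & rank & size of $n$ & elementary divisors\\ \hline
 I   & $K\ge2R_0$ & $n\ge H^4$ & arbitrary\\
 II  & $K\ge2R_0$ & $n\ge H^3$ & $d_{R_0}\le H^{1/2}$\\
 III & $k\ge k_0$ & $n\ge 2H^{\theta+\eps}$, $H$ large & $d_{R_0}>H^{1/2}$\\ \hline
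\end{tabular}
\end{center}
\medskip

\noindent Case I is auxiliary. It will be applied to a sublattice in Case III.

\Head{Cases I and II} After enlarging $H$, we may assume that $n=H^4$ in Case I and $n=H^3$ in
Case II. For coprime $a,q$ and $w\in L^\#$, let
\[
 \calG(a,q,w)=q^{-K}\sum_{x\in L/qL}\ee\Bigl(\frac{aQ(x)+b(w,x)}q\Bigr).
\]
Translating $x$ by elements of $L(q)$ shows that $\calG(a,q,w)=0$ unless $w$ lies in a fixed coset
of $qL(q)^\#$. Squaring the sum gives
\begin{equation}\label{G}
 |\calG(a,q,w)|\le[L:L(q)]^{-1/2}\ll\min\bigl\{(H/q)^{K/2},\ (d_{R_0}/q)^{R_0/2}\bigr\}.
\end{equation}

We first bound the singular series
$\mathfrak S=\sum_q\sum_a\calG(a,q,0)\ee(-an/q)=\prod_p\sigma_p$ from below, with an exponent
independent of $K$. If $p\nmid2d_5$, the first inequality in \eqref{G} gives
$|\sigma_p-1|\le(p^{3/2}-1)^{-1}$. For the other primes, let $\nu=\ord_pn$ and choose $x_0\in L_p$
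with $Q(x_0)=n$. The sublattice $\Z_px_0\perp T$, where $T=x_0^\perp$, has index at most
$p^{\ord_p2n}$.

Split $T=T_1\perp T_2$, where $T_1$ has rank $4$ or $5$ and consists of the first blocks of a
splitting into modular lattices of rank at most $2$, ordered by scale. By (P2), for each
$y_2\in4T_2$ there is $y_1\in T_1$ with $Q(y_1)=-Q(y_2)$. Thus the vectors $y\in T$ with
$Q(y)\equiv0\pmod{p^{\nu+3}}$ have relative measure at least $|4|_p^Kp^{-5(\nu+3)}$. For each such
$y$, the equation $Q(\lambda x_0+y)=n$ has a solution $\lambda\in\Z_p$. Since
$\sigma_p=\lim_tp^t\operatorname{vol}\{x:Q(x)\equiv n\bmod p^t\}$, we obtain
$\sigma_p\ge|2|_p^{2K+1}p^{-6\nu-15}$. By \eqref{basic},
\begin{equation}\label{SS}
 \mathfrak S\gg n^{-6}d_5^{-15}\gg H^{-54}.
\end{equation}

Let $r(n)$ be the number of representations of $n$, and put
$F(\alpha)=\sum_{x\in L}\ee((\alpha+i/n)Q(x))$. Then
\[
 \exp(-2\pi)\,r(n)=\int_0^1F(\alpha)\ee(-n\alpha)\,d\alpha .
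\]
For $\alpha=a/q+\xi$, put $z=\xi+i/n$, $u=n|z|\ge1$ and $X=qu$. Poisson summation gives
\begin{equation}\label{poisson}
 F(\alpha)=D^{-1/2}(-iz)^{-K/2}\sum_{w\in L^\#}\calG(a,q,w)\,\ee\Bigl(-\frac{Q(w)}{q^2z}\Bigr).
\end{equation}
The last exponential has absolute value $\exp(-2\pi nQ(w)/X^2)$.

We bound $\Theta=D^{1/2}n^{-K/2}|F(\alpha)|$ in two ways. The minima $\mu_i'$ of $L(q)$ satisfy
$q/2\le\mu_i'\le q^2\mu_i$, and $[L:L(q)]^2\asymp\prod\mu_i'/\mu_i$. Applying \eqref{gauss} to a coset
of $qL(q)^\#$, we get
\begin{equation}\label{b1}
 \Theta\ll\prod_iu^{-1/2}\Bigl(\frac{\mu_i}{\mu_i'}\Bigr)^{1/4}
 \Bigl(1+u\sqrt{\mu_i'/n}\Bigr)
 \ll\Bigl(\frac HX\Bigr)^{K/4}+\Bigl(\frac{HX}n\Bigr)^{K/2}.
\end{equation}
Applying \eqref{gauss} to $L^\#$ itself, and using \eqref{basic} and \eqref{G}, we get
\begin{equation}\label{b2}
 \Theta\ll(d_{R_0}/X)^{R_0/2}\bigl(1+X\sqrt{H/n}\bigr)^K.
\end{equation}

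Let $X_0=H^{5/4}$ in Case I and $X_0=H^{1-1/K}$ in Case II. The major arcs are defined by
$X\le X_0$. They are disjoint because $2X_0^2<n$. By Dirichlet's theorem, every other $\alpha$ has an
approximation with $X_0<X\le\sqrt{2n}$. For such $\alpha$, \eqref{b1} gives $\Theta\ll H^{-75}$ in
Case I, and also in Case II when $X\ge H^{1+300/K}$. In the remaining range of Case II, \eqref{b2}
gives $\Theta\ll H^{-499}H^{300}$.

On the major arcs we have $n/X^2\ge H^{1+2/K}$. By \eqref{basic}, the terms with $w\ne0$ in
\eqref{poisson} contribute to $\Theta$ less than any power of $H$. We extend the contribution of
$w=0$ to all $q$, all $a$ and all real $\xi$. The triples $(q,a,\xi)$ with $X\le Z$ have total
measure $O(Z^2/n)$. By \eqref{G} and a dyadic decomposition, the extension adds at most
$D^{-1/2}n^{K/2-1}$ times
\[
 O\bigl(X_0^2\min\{(H/X_0)^{K/2},\ (d_{R_0}/X_0)^{R_0/2}\}\bigr)=O(H^{-400}).
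\]
Evaluating the integral over $\xi$, we conclude that
\[
 r(n)=\frac{(2\pi)^{K/2}}{\Gamma(K/2)}\,D^{-1/2}n^{K/2-1}\bigl(\mathfrak S+O(H^{-71})\bigr).
\]
By \eqref{SS} this is positive. Hence $n\to L$ in Cases I and II.

\Case{III} In III-1 and III-2 we find a vector $x\in L$ with
\begin{equation}\label{goal}
 Q(x)\equiv n\pmod{4d_R},\qquad Q(x)\le H^{\theta+\eps}.
\end{equation}
In III-3 we represent $n-Q(x)$ in the orthogonal complement of $x$.

\Head{III-1. A measure on the local solutions} Fix a prime $p$ and an integer $e>s=\ord_pd_3$. Put
$f=e-s$ and
\[
 \Omega=\{x\in L_p:Q(x)\equiv n\bmod p^e\}.
\]
This set is not empty. We claim that there is a probability measure $\omega_p$ on $\Omega$ such that
\begin{equation}\label{decay}
 \Bigl|\int\chi\,d\omega_p\Bigr|\le3p^{-f/40}
\end{equation}
for every character $\chi$ of $L_p$ of order $p^j$ with $e-f/20<j\le e$.

Put $l=\lfloor f/20\rfloor$, so that $j\ge e-l$. If $f<20$ and $p=2$, the claim is trivial. So we
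assume that $p$ is odd whenever $f<20$. In that range $j=e$, and a bound $3p^{-1/2}$ is enough.

\Case{III-1 a} $e=1$: Then $b$ has rank at least $3$ modulo $p$, so
$|\calG(a,p,w)|\le p^{-3/2}$. It follows that $\operatorname{vol}\Omega\ge p^{-1}-p^{-3/2}$ and
$|\int_\Omega\chi|\le p^{-3/2}$. The normalized Haar measure on $\Omega$ satisfies \eqref{decay}.

From now on let $e\ge2$ and $e'=e-l-1$. Then $e/2\le e'<j$.

\Case{III-1 b} $b(x_0,L_p)\subseteq p^{l+1}\Z_p$ for some $x_0\in\Omega$: Then
$x_0+p^{e'}L_p\subseteq\Omega$. For the uniform measure on this coset the integral vanishes.

In the remaining cases no such point exists. Fix $x_0\in\Omega$, and write
$b(x_0,L_p)=p^\beta\Z_p$ with $\beta\le l$. For any $y$ with $b(x_0,y)=p^\beta$ we have
$L_p=\Z_py\oplus T$, where $T=x_0^\perp$. Suppose that $z\in T$ and an integer $\gamma>l$ satisfy
\begin{equation}\label{z}
\begin{gathered}
 \ord_pQ(z)=e-\gamma,\qquad \gamma+\beta\le e/2,\\
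 b(z,L_p)\subseteq p^{l+1}\Z_p,\qquad b(z,y)\in p^{\gamma+\beta}\Z_p.
\end{gathered}
\end{equation}
Choose $u\in\Z_p$ and $v\in p^{e'}T$ uniformly and independently, and let $\omega_p$ be the
distribution of
\begin{equation}\label{parabola}
 x=x_0+\lambda y+uz+v,\qquad\lambda=-p^{-\beta}Q(z)u^2 .
\end{equation}
Then
\[
 Q(x)-Q(x_0)=\lambda^2Q(y)+\lambda u\,b(y,z)+b(\lambda y+uz,v)+Q(v).
\]
By \eqref{z} each term is divisible by $p^e$, so $x\in\Omega$.

The integral over $v$ vanishes unless $\chi$ is trivial on $p^{e'}T$. In that event $\chi$ has
order $p^j$ on $\Z_py$. Then $\chi(\lambda y+uz)=\ee_p(c_2u^2+c_1u)$, where $\ee_p$ is the standard
character of $\Q_p/\Z_p$ and $\ord_pc_2=e-\gamma-\beta-j\le l-\gamma$. The bound for a quadratic
Gauss sum gives
\begin{equation}\label{quad}
 \Bigl|\int\chi\,d\omega_p\Bigr|\le\sqrt2\,p^{-(\gamma-l)/2}.
\end{equation}

\Case{III-1 c} $f\ge20$: By (P1), $d_1(T)\mid d_3$. So some $z_0\in T$ has $a=\ord_pQ(z_0)\le s$.
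Take $z=p^iz_0$, with $i$ chosen so that $\gamma=e-a-2i\in\{3l,3l+1\}$. Then
$i\ge(17l-1)/2\ge4l+1$ and $e\ge20l$, so \eqref{z} holds. Since $l\ge f/40$, \eqref{quad} implies
\eqref{decay}.

\Case{III-1 d} $f<20$: Now $l=\beta=0$. If $p\nmid n$, choose $y=x_0/(2Q(x_0))$. If $p\mid n$, choose
any $y$ with $b(x_0,y)=1$. In both cases $x_0$ and $y$ span a unimodular lattice, of rank $1$ or $2$
respectively, and it splits $L_p$. Diagonalizing its complement, we find $z_0$ orthogonal to $x_0$
and $y$ with
\[
 a=\ord_pQ(z_0)\le s,\qquad b(z_0,L_p)=p^a\Z_p .
\]
Take $z=p^iz_0$, with $i\ge0$ chosen so that $\gamma=e-a-2i\in\{1,2\}$. If $\gamma\le e/2$, then
\eqref{z} holds and \eqref{quad} proves the claim. Two possibilities remain.

\Case{III-1 d(1)} $\gamma=2$ and $e=3$: Here $a=1$ and $i=0$. In \eqref{parabola} replace $\lambda$ by
$\lambda-Q(y)\lambda^2$. Then again $x\in\Omega$. The phase becomes $c_4u^4+c_2u^2+c_1u$, with
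$\ord_pc_2=-2$ and $\ord_pc_4\ge-1$. Its integral over a class of $u$ modulo $p$ vanishes unless
$p(2c_2u+c_1)\in\Z_p$. This holds for at most one class, so the integral is at most $1/p$ in absolute
value.

\Case{III-1 d(2)} $\gamma=2$ and $e=2$: Here $a=0$. So the quotient $W$ of $L/pL$ by its radical has
dimension at least $2$, and at least $3$ if $p\mid n$. The nonzero solutions of $Q=n$ in $W$ are
therefore equally distributed among at least $(p-1)/2$ lines.

Take the normalized Haar measure on $\Omega$. Since Case III-1 b is excluded, Hensel's lemma shows
that it projects to the uniform measure on these solutions. The class of $x$ modulo $p$ contributes
to the integral only if $\chi$ is trivial on $p\,x^\perp$. As $\chi$ has order $p^2$, this confines
$x$ to one line of $W$. Hence the integral is at most $2/(p-1)$ in absolute value. This completes the
proof of \eqref{decay}.

\Head{III-2. A short solution of the congruence} Put $G=8d_R$. For $p\mid G$ let $e_p=\ord_pG$ and
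$f_p=e_p-\ord_pd_3$. If $f_p>0$, take $\omega_p$ from III-1. If $f_p=0$, take any probability measure
on the solutions modulo $p^{e_p}$. The product of these measures induces a probability measure
$\omega$ on $L/L(G)$. On every class in its support we have $Q\equiv n\pmod{4d_R}$.

For $w\in L(G)^\#$, let $q=\prod p^{j_p}$ be the order of $w$ modulo $L^\#$. It divides $G$. Put
\[
 S(w)=\{p\mid G:j_p>e_p-f_p/20\}.
\]
For a set $S$ of prime divisors of $G$, put
\[
 t_S=\prod_{p\in S}p^{f_p},\qquad \Lambda_S=\{w\in L(G)^\#:S(w)\subseteq S\}.
\]
Note that $\Lambda_S$ is a lattice. By \eqref{decay},
\begin{equation}\label{hat}
 |\widehat\omega(w)|\le3^{|S(w)|}\,t_{S(w)}^{-1/40}.
\end{equation}

We now bound the minimum of $\Lambda_S$. This is the only place where the two kinds of lattices are
treated differently. Define $\Delta$ and $\kappa$ as follows.

\medskip
\begin{center}
\begin{tabular}{l|l|l}\hline
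 $L$ & $\Delta$ & $\kappa$\\ \hline
 quadratic & $d_1d_2\cdots d_k$ & $k-2$\\
 Hermitian & $d_2d_4\cdots d_{2k}$ & $k-1$\\ \hline
\end{tabular}
\end{center}
\medskip

\noindent In both cases $\Delta\ll H^k$, using (P3) in the second. Exactly $\kappa$ of the displayed
factors have index at least $3$, and $\theta=1+2(k-1)/\kappa$.

Let $0\ne w\in\Lambda_S$ have order $q$. Write $w=(r/q)w_0$, with $w_0$ primitive in $L^\#$ and
$\gcd(r,q)=1$. Take the basis $v_i$ from (P1), and put $\ell_i=b(w_0,v_i)\in\Z$. Then
\[
 B:=b(w_0,w_0)=\sum_{i,i'}(A^{-1})_{ii'}\,\ell_i\ell_{i'} .
\]
The matrix $A^{-1}=U^{-1}\operatorname{diag}(d_i^{-1})$ is symmetric, so
$(A^{-1})_{ii'}\in d_i^{-1}\Z$. Thus $\Delta B$ is an integral combination of the integers
$(\Delta/d_i)\ell_i$.

Fix an odd prime $p\mid q$, and drop the subscript $p$ from $e,f,j$. We have $\ord_pd_i\ge e-f$ for
$i\ge3$, and $\ord_pd_i\ge e$ for $i\ge R$. If $i\le2$, this gives
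$\ord_p(\Delta/d_i)\ge\kappa e-Rf$. If $i\ge3$, it gives $\ord_p(\Delta/d_i)\ge(\kappa-1)e-Rf$. In
the latter case we also have $p^fv_i\in L(G)_p$, whence $\ord_p\ell_i\ge j-f$. Since $j\le e$, both
cases yield
\[
 \ord_p(\Delta B)\ge\kappa j+(\kappa-1)(e-j)-(R+1)f .
\]
For $p=2$ the same holds up to a term $O(1)$, caused by the factor $8$ in $G$.

If $p\notin S$, then $e-j\ge f/20$, and the right side is at least $\kappa j$ because
$\kappa-1\ge20(R+1)$. Since $\Delta B$ is a positive integer, it follows that
\[
 q^\kappa\ll t_S^{R+1}\Delta B\ll t_S^{R+1}H^kB .
\]
Put $\delta=2(R+1)/\kappa$. Using $B\ge1/(2H)$ from \eqref{basic}, we obtain
\begin{equation}\label{long}
 Q(w)\ge\frac B{2q^2}\gg t_S^{-\delta}H^{-2k/\kappa}B^{1-2/\kappa}\gg t_S^{-\delta}H^{-\theta}.
\end{equation}

Let $Y=H^{\theta+\eps/2}$ and $c_0=Y^{K/2}(\det L(G))^{-1/2}$. By Poisson summation,
\begin{equation}\label{P}
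 \sum_{x\in L}\omega(x)\exp(-2\pi Q(x)/Y)
 =c_0\sum_{w\in L(G)^\#}\widehat\omega(w)\exp(-2\pi YQ(w)).
\end{equation}
The term $w=0$ in the last sum is $1$. By \eqref{hat}, the other terms contribute at most
\[
 \sum_S3^{|S|}t_S^{-1/40}\,\Sigma_S,\qquad\text{where}\quad
 \Sigma_S=\sum_{0\ne w\in\Lambda_S}\exp(-2\pi YQ(w)).
\]
Here $\sum_S3^{|S|}=H^{o(1)}$, since $G\ll H^2$. If $t_S\le H^{\eps/4}$, then \eqref{long} shows that
$\Sigma_S$ is smaller than any power of $H$.

For the other sets $S$, observe that
\[
 \prod_i\frac{\mu_i(L(G))}{\mu_i(L)}\ll[L:L(G)]^2\ll H^{4R},
\]
and that every factor is at least $1$. Each minimum of $L(G)^\#$ below $1/Y$ accounts for a factor
$\gg Y/H\ge H^{2+\eps/2}$. So $L(G)^\#$ has at most $2R$ such minima, and the same is true of its
sublattice $\Lambda_S$. Now \eqref{gauss} and \eqref{long} give $\Sigma_S\ll t_S^{\delta R}$. Our choice
of $k_0$ ensures that $\delta R\le1/80$. So the sets with $t_S>H^{\eps/4}$ contribute at most
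$H^{-\eps/320+o(1)}$.

Hence \eqref{P} is at least $c_0/2$. On the other hand, $c_0\ge H^{-O(1)}$, and the vectors with
$Q(x)>H^{\theta+\eps}$ contribute at most $H^{O(1)}\exp(-\pi H^{\eps/2})$ to the left side.
Therefore some $x$ in the support of $\omega$ satisfies \eqref{goal}.

\Head{III-3. The remainder} Put $g=d_{R_0}$, so that $H^{1/2}<g\ll H^2$ and
$[L:L(g)]\ll H^{2R_0}$. Apply (P4) to the vector $x$ of \eqref{goal}, with $Z=H^4$ and $J=50R_0$. We
obtain a primitive sublattice $N$ of $L(g)$ which is orthogonal to $x$, has corank at most $J+1$, and
has height $O(H^{1.1})$. By (P1),
\[
 d_4(N)\mid d_{2J+6}(L(g))\mid d_{2J+6+2R_0}(L)\mid d_R .
\]
By (P2) and \eqref{goal}, $N$ locally represents $n'=n-Q(x)$, and $n'\ge H^3$.

The form $2Q/g$ is integer-valued on $N$ and has height $O(H^{1.1}/g)$. It locally represents the
large integer $2n'/g$. Moreover,
\[
 \frac{2n'/g}{(H^{1.1}/g)^4}\ge\frac{g^3}{H^{1.4}}\ge H^{0.1}.
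\]
So Case I applies to this form, and $n'=Q(y)$ for some $y\in N$. Then $Q(x+y)=n$, which settles
Case III.

\Head{Lattices with large exceptions} Let $k\ge5$ and let $H$ be large. Both constructions combine
anisotropy with a parity condition. The use of parity goes back to Watson's example
$\qf{2,\dots,2,a}$ with $a$ odd.

\smallskip
\emph{Hermitian lattices.} Choose a prime $p\asymp H$ that is inert in $E$, and put $a=p+2$. Consider
the free Hermitian lattice
\[
 L=\qf{a,2p,\dots,2p}
\]
of rank $k$. We take $p$ small enough that its height is at most $H$. Let $n$ be the largest integer
below $ap^2$ with $p\mid n$ and $n\equiv a\pmod8$. The first summand represents $n$ over $\Z_2$, and
the other summands represent it at every odd prime.

In a global representation, the first coordinate $x$ would have odd norm divisible by $p$. Since $p$
is inert, $x$ would be a nonzero multiple of $p$, giving $n\ge ap^2$. Hence $n$ is an exception, and
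$n\gg H^3$.

\smallskip
\emph{Quadratic lattices.} Choose distinct odd primes $p_1,\dots,p_{k-1}\asymp H^{1/(k-2)}$ whose
product $P$ satisfies $2P/p_i\le H$ for all $i$. Since $P\ll H^{4/3}$, the P\'olya--Vinogradov
inequality provides an odd $a\in[H/2,H]$ such that $-2aP/p_i$ is a quadratic nonresidue modulo $p_i$
for every $i$. Consider
\[
 L=\qf{a,\ 2P/p_1,\ \dots,\ 2P/p_{k-1}}.
\]
Let $n$ be the largest integer below $aP^2$ with $P\mid n$ and $n\equiv a\pmod8$. The first summand
represents $n$ over $\Z_2$. At $p_i$, there are $k-2\ge3$ coefficients of order one, and together
they represent all of $p_i\Z_{p_i}$. At any other prime, at least four coefficients are units. So $n$
is locally represented.

In a global representation, the first coordinate would be odd. By the choice of $a$, it would also be
divisible by every $p_i$, giving $n\ge aP^2$. Hence $n$ is an exception, and $n\gg H^{3+2/(k-2)}$.

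\Head{Representations of lattices} Let $L$ be a quadratic lattice of height at most $H$. Let
$(M,Q_M)$ be a quadratic lattice of rank $m$ that is locally represented by $L$, and whose minimum
$\mu$ is at least a large constant times $H^{3+\eps}$. We show that $M\to L$ when $k$ is large in
terms of $m$ and $\eps$.

By Voronoi's reduction theory \cite{Vo}, there is a finite set $\mathcal F_0$ of integral linear
forms in $X_1,\dots,X_m$, depending only on $m$, such that in a suitable basis of $M$
\[
 Q_M=\sum_{\ell\in\mathcal F_0}c_\ell\,\ell^2,\qquad c_\ell\ge0 .
\]
We may assume that $\mathcal F_0$ contains all $X_i$ and all $X_i+X_j$.

For a small constant $c>0$, the set $I$ of forms with $c_\ell\ge c\mu$ has no nontrivial common zero.
Otherwise it would have a nonzero integral one of bounded size, whose norm would be less than $\mu$.
So $\sum_I\ell^2-\eta\sum_{\mathcal F_0}\ell^2$ is positive definite for some rational $\eta>0$, and is
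a positive combination of squares of integral linear forms. There are finitely many possibilities for
$I$. Rewriting the part $c\mu\sum_I\ell^2$ of $Q_M$ in this way, we obtain
\[
 Q_M=\sum_{\nu=1}^rc_\nu\ell_\nu^2,\qquad c_\nu\gg\mu,
\]
where $r\le r_0(m)$ and the $\ell_\nu$ include all of $\mathcal F_0$.

Choose $J$ large in terms of $m$ and $\eps$, and put $R'=4+2(m+r_0+J)$ and $G'=8d_{R'}$. By
\eqref{basic}, $G'\ll H^{1+\eps/4}$ when $k$ is large. The Chinese remainder theorem gives a linear map
$\phi:M\to L$ with $Q\circ\phi\equiv Q_M\pmod{G'}$ coefficientwise. After reduction modulo $G'L$, the
images of the basis vectors have norm $O(HG'^2)$.

Round each $c_\nu$ to a multiple of $G'/2$. Every integer-valued form multiplied by $2$ is an integral
combination of the $X_i^2$ and $(X_i+X_j)^2$. So we can adjust the coefficients of these squares to
get
\[
 Q_M=Q\circ\phi+\sum_{\nu=1}^rn_\nu\ell_\nu^2,\qquad
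 4d_{R'}\mid n_\nu,\qquad n_\nu=c_\nu+O(HG'^2)\gg\mu .
\]

Number the terms so that $n_1\le\dots\le n_r$. We choose successively $y_\nu\in L$ of norm $n_\nu$,
orthogonal to $\phi(M)$ and to $y_1,\dots,y_{\nu-1}$. At step $\nu$, (P4) with $g=1$ gives a sublattice
$N$, orthogonal to these vectors, of height $\ll Hn_\nu^{2(m+r_0)/J}$. By (P1), $d_4(N)\mid d_{R'}$, so
$N$ represents $n_\nu$ locally by (P2). For $J$ large, $n_\nu$ exceeds a large constant times the
$(3+\eps/2)$-th power of the height of $N$. Hence Cases II and III give $n_\nu\to N$ when $k$ is
large. The map $X\mapsto\phi(X)+\sum_\nu\ell_\nu(X)y_\nu$ is then a representation of $M$ by $L$.

For a lower bound, let $k\ge2m+3$. Take the quadratic lattice $L$ and the exception $n$ constructed
above, and put $M=\qf{n,4Dn,\dots,4Dn}$. By (P1) and (P2) we can choose successive orthogonal vectors
with these norms in every $L_p$. So $M$ is locally represented and has minimum $n$, but
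$M\not\to L$.

\begin{Rmk}
No attempt was made to minimize $k_0$. The lower bounds hold for every $k\ge5$, but we do not
determine the optimal exponent for $5\le k<k_0$.
\end{Rmk}

Cases II and III, together with the two constructions, prove the following theorem.

\begin{Thm}\label{T1}
There is an absolute constant $k_0$ with the following property. Let $k\ge k_0$ and $\eps>0$.
\begin{enumerate}
\item Let $E$ be an imaginary quadratic field. A Hermitian lattice over $E$ of rank $k$ and height at
most $H$ represents every locally represented integer
\[
 n\ge C(E,k,\eps)\,H^{3+\eps}.
\]
For every large $H$, some such lattice has an exception $n\gg H^3$.
\item A quadratic lattice of rank $k$ and height at most $H$ represents every locally represented
integer
\[
 n\ge C(k,\eps)\,H^{3+\frac2{k-2}+\eps}.
\]
For every large $H$, some such lattice has an exception $n\gg H^{3+\frac2{k-2}}$.
\end{enumerate}
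\end{Thm}

This gives a finite test for the lattices that arise in escalation, whatever the target set.

\begin{Cor}
Let $\mathcal S$ be a set of positive integers. Let $L$ be a quadratic or Hermitian lattice of rank
$k\ge k_0$ that is generated by vectors of norm at most $H$ and represents all of $\mathcal S$
locally. If $L$ represents the elements of $\mathcal S$ up to $CH^{\theta+\eps}$, with $\theta$ as in
\eqref{theta} and $C$ as in Theorem \ref{T1}, then it represents all of $\mathcal S$. The statement is
false for any smaller value of $\theta$.
\end{Cor}

For represented lattices of higher rank we have proved the following.

\begin{Thm}\label{T2}
Let $m\ge1$ and $\eps>0$, and let $k$ be sufficiently large in terms of $m$ and $\eps$. A quadratic
lattice of rank $k$ and height at most $H$ represents every locally represented quadratic lattice of
rank $m$ whose minimum is at least $C(m,k,\eps)H^{3+\eps}$. For no $k\ge2m+3$ can the exponent be
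taken smaller than $3+2/(k-2)$.
\end{Thm}

\end{document}
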